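\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defn}{Definition}[section]
\newtheorem*{thm1}{Theorem 1}
\newtheorem*{thm2}{Theorem 2}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fm}{\mathfrak{m}}
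\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ls}{\lesssim}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Tr}{Tr}

\title{Prime tuples in number fields of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $k\geq 3$ and let $K$ be a number field, not a CM field, whose degree is large in terms of $k$. We show that almost all admissible $k$-tuples of integers of $K$ satisfy the prime $k$-tuples conjecture, that is, $x+h_1,\ldots,x+h_k$ are prime elements for infinitely many $x$. Moreover, the first two shifts may be prescribed, and each further shift only has to avoid a finite set whose size is bounded in terms of $k$ and the degree.
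\end{abstract}

\section{Introduction}

The prime $k$-tuples conjecture of Dickson \cite{Dic04} and Hardy--Littlewood \cite{HL23} asserts that $x+h_1,\ldots,x+h_k$ are simultaneously prime infinitely often, provided that $\{h_1,\ldots,h_k\}$ is \emph{admissible}, i.e.\ misses a residue class modulo every prime. It has not been verified for any specific set of $k\geq2$ integers. After the work of Zhang \cite{Zha14}, however, Maynard \cite{May15} and independently Tao proved the following.

\begin{thmA}
For every $k$ there is a $k_0$ such that every admissible set of $k_0$ integers has a $k$-element subset which satisfies the conjecture.
\end{thmA}

Maynard deduced that the conjecture holds for a positive proportion of admissible $k$-tuples. The same conjecture is expected for the prime elements of a number field $K$, meaning the generators of non-zero prime ideals of its ring of integers $\OO$; see Gross and Smith \cite{GS00}.

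\begin{defn}
A finite set $\HH\subseteq\OO$ is admissible if it misses a residue class modulo every prime ideal. It is prime-producing if there are $x\in\OO$ of arbitrarily large norm such that $x+h$ is a prime element for all $h\in\HH$.
\end{defn}

Castillo, Hall, Lemke Oliver, Pollack and Thompson \cite{CHLPT15} carried Theorem A over to this setting, and Rahaman \cite{Rah24} treated general linear forms.

\begin{thmB}
For every $k$ and $K$ there is a $k_0$ such that every admissible subset of $\OO$ with $k_0$ elements has a prime-producing subset with $k$ elements.
\end{thmB}

Again this yields only a small positive proportion of the admissible tuples, and it gives no control over which shifts occur. In other directions, Kai \cite{Kai23} extended the Green--Tao--Ziegler theorem to number fields; that theorem excludes parallel forms such as $x+h_1$, $x+h_2$. Sawin and Shusterman \cite{SS22} settled the case $k=2$ in $\mathbb{F}_q[T]$ for suitable $q$.

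In this paper we raise the proportion to one in all non-CM fields of large degree, with a strong bound on the exceptional set.

\begin{thm1}
For every $k\geq3$ there are constants $n_0=n_0(k)$ and $C_0=C_0(k)$ with the following property. Let $K$ be a number field of degree $n\geq n_0$ which is not a CM field. Then there is a family $\cG$ of prime-producing subsets of $\OO$ such that
\begin{itemize}
\item[(i)] every admissible pair belongs to $\cG$;
\item[(ii)] if $\cT\in\cG$ and $|\cT|<k$, then there are at most $C_0^n$ elements $h\in\OO$ for which $\cT\cup\{h\}$ is admissible and does not belong to $\cG$.
\end{itemize}
In particular, a set of $m$ elements of $\OO$ has at most $kC_0^n\,m^{k-1}$ admissible $k$-element subsets which are not prime-producing.
\end{thm1}

A positive proportion of the $k$-element subsets of a large box are admissible, so the conjecture holds for $100\%$ of them. We derive Theorem 1 from a version inside one admissible set, in which the number of exceptions does not depend on $K$.

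\begin{thm2}
For every $k\geq3$ there is a $J=J(k)$ such that the following holds. Let $K$ be as in Theorem 1 and let $\HH\subseteq\OO$ be finite and admissible. Then there is a family $\cG(\HH)$ of prime-producing subsets of $\HH$, containing all pairs, such that for each $\cT\in\cG(\HH)$ with $|\cT|<k$ there are fewer than $J$ elements $h\in\HH$ with $\cT\cup\{h\}\notin\cG(\HH)$.
\end{thm2}

\underline{Remarks.}
\begin{itemize}
\item For $k=3$, Theorem 1 says that $x$, $x+2$, $x+h$ are infinitely often prime for all admissible $h\in\OO$, with finitely many exceptions.
\item For $k\geq3$ we do not obtain the conjecture for every admissible tuple. The proof bounds the number of exceptional shifts but does not locate them.
\item Symmetry gives specific triples. Let $K/F$ be Galois, let $\{h_1,h_2\}\subseteq\OO\cap F$ be admissible, and let $h_3\equiv h_1 \pmod{(J+2)!}$ have degree at least $J$ over $F$. Applying Theorem 2 to $h_1,h_2$ and $J$ conjugates of $h_3$ shows that $\{h_1,h_2,h_3\}$ is prime-producing.
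\item All totally real fields and all fields of odd degree are covered, once $n\geq n_0$.
\end{itemize}

If $u$ is a unit then $x+hu$ is prime exactly when $xu^{-1}+h$ is. We may therefore study the averages
\begin{equation}\label{1.1}
\EE_u\,\EE_x\ \Lambda(x+h_1u)\cdots\Lambda(x+h_ku),
\end{equation}
where $x$ runs over a box of volume about $X$ and $u$ over a set of units, whose size is a power of $\log X$. The proof has three parts.

The first is a transference argument. We bound the primes by a sieve weight $\nu$, as in \cite{GT08,TZ08}, and prove that $\nu-1$ is negligible in averages like \eqref{1.1}. The PET induction of Bergelson \cite{Ber87}, and its weighted form due to Tao and Ziegler \cite{TZ08}, rely on translating the variable $u$. This is not possible for units, so we give a variant which translates only $x$. It lets us drop the weight $\nu$ from second moments of dual functions, which is the densification step of Conlon, Fox and Zhao \cite{CFZ15}, used at polylogarithmic scales in \cite{TZ15}.

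In the second part we show that $\EE_u\,e(u\alpha)$ is small outside a set of measure $X^{-9/10}$, on which a Vinogradov-type bound for primes suffices. This division follows the work on the Linnik--Goldbach problem \cite{Lin53,Gal75,PR03}. The measure bound is in the spirit of the theorems of Rudolph and Host \cite{Rud90,Hos95}, see also \cite{EL03,BLMV09}, but we prove it directly. It saves only a constant factor in the exponential sum, and the first part is what makes that enough. At this point pairs are understood.

The third part passes from pairs to $k$-tuples. We regularize the dual functions belonging to $J$ candidates for the next shift and prove a Bessel-type inequality for them. Reducing an average over one shift to pair correlations is familiar for bounded functions \cite{MRT15}. For primes a direct reduction requires $J$ to exceed $\log X$; the regularization allows $J$ to be bounded.

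\subsection*{Further directions.}
The exceptional sets should be empty. Information on pairs alone is unlikely to show this, since a function which behaves on each short window like a linear phase of random frequency has no pair correlations but can have triple correlations. In a CM field a finite index subgroup of the units lies in the real subfield, and Lemma \ref{lem4.1} below fails. The method says nothing about $\Q$.

\section{The sieve majorant and its correlations along units.}

Let $V$ be the set of infinite places of $K$, let $d_v=[K_v:\R]$ and $K_\infty=\prod_{v\in V}K_v$. For $y\in K_\infty$ put
\[
\|y\|=\max_v|y_v|,\qquad N(y)=\prod_v|y_v|^{d_v},\qquad e(y)=\exp(2\pi i\Tr y).
\]
Volume is normalized so that $\OO$ has covolume one. We write $\OO^\vee$ for the inverse different and give $\TT=K_\infty/\OO^\vee$ total mass one; integrals over frequencies use this normalization. The residue of $\zeta_K$ at $1$ is $\varrho_K$. We often use the standard bound
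\begin{equation}\label{2.1}
\prod_{\fp\mid\fa}\Big(1+\frac{C}{N\fp}\Big)\ll_{K,C}(\log\log 3N\fa)^{C}.
\end{equation}

The parameters are chosen in the following order. Put $t=(2k+1)2^{4^k}$. Take $J$ large in terms of $k$, put $\eps=J^{-5}$, take $r$ large in terms of $k$ and $J$, and put $n_0=9(r+1)/\eps$. Next fix $K$, an admissible set $\HH$, and a small $\eta>0$. Finally $B\to\infty$ along a sequence given in Section 4, and
\[
X=B^n,\qquad L=\log X,\qquad \cD=(\HH-\HH)\setminus\{0\}.
\]
Constants implied by $\ls$ and $O_k$ depend on $k$ only, and \emph{not} on $J$, $K$ or $\eta$. The symbols $\ll$, $O$, $o(1)$ may depend on everything except $B$. By $o_\eta(1)$ we mean a quantity bounded by $c(\eta)+o(1)$, where the function $c$ depends only on $k,J$ and tends to zero with $\eta$.

We will work in residue classes modulo an ideal $\fw$, with units congruent to $1$. These units must still have large order modulo most other primes. The following variant of Romanov's theorem \cite{Rom34} provides such a modulus.

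\begin{lem}\label{lem2.1}
Let $C\geq4$. There is a unit $\theta$, with $|\theta_v|\notin(1/3,3)$ for all $v$, such that $\fw=(\theta-1)$ is divisible by every element of $\cD$ and
\begin{equation}\label{2.2}
\sum_{\substack{\fd\neq\OO\\ (\fd,\fw)=1}}\frac{\mu^2(\fd)\,C^{\omega(\fd)}}{N\fd\,\ord_\fd(\theta)}\leq\eta .
\end{equation}
\end{lem}

\begin{proof}
By Dirichlet's unit theorem some unit $\theta_0$, and hence each of its positive powers, has the first two properties. Let $E(m)=\prod_{\fp\mid\theta_0^m-1}(1+C/N\fp)$, so that $E(m)\ll(\log 2m)^C$ by \eqref{2.1}. For small $\sigma>0$ choose $m\geq1$ maximizing $E(m)m^{-\sigma}$, and put $\theta=\theta_0^m$. Then $m^\sigma\leq E(m)$, whence $\log m\leq\sigma^{-2}$.

Let $\lambda_s$ be the total of $\mu^2(\fd)C^{\omega(\fd)}/N\fd$ over the $\fd$ in \eqref{2.2} with $\ord_\fd(\theta)=s$. By maximality,
\[
\lambda_s\leq E(ms)/E(m)-1\leq s^\sigma-1.
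\]
Applying \eqref{2.1} to $\prod_{s\leq S}(\theta^s-1)$ gives $\sum_{s\leq S}\lambda_s\ll(\log 2mS)^C$, uniformly in $\sigma$. Splitting at $S=\exp(\sigma^{-1/3})$ we find
\[
\sum_s\lambda_s/s\ll\sigma^{1/3}+\sigma^{-2C}\exp(-\sigma^{-1/3}),
\]
which tends to zero with $\sigma$.
\end{proof}

Fix such a $\theta$, with $C$ large in terms of $k$. Let $\Gamma$ be the group of units congruent to $1$ modulo $\fw$. By admissibility we can fix $b\in\OO$ with $b+h$ coprime to $\fw$ for all $h\in\HH$. In Section 4 we construct a random element $u\in\Gamma$ and an integer $I\asymp L^{1/4}$ such that
\begin{itemize}
\item[(U1)] $\|u\|\leq Be^{-I}$;
\item[(U2)] $u=\theta^ju'$, where $j$ is uniform on $\{1,\ldots,I\}$ and independent of $u'$;
\item[(U3)] every value of $u$ has probability $O(L^{-r})$.
\end{itemize}
Only these properties are used in Sections 2 and 3.

Let $\Omega=\{y:\|y-2\|\leq1\}$, let $\one$ be the indicator function of $B\Omega$, and let $Y=\vol(B\Omega)/N\fw$. The symbol $\EE_x$ stands for $Y^{-1}$ times the sum over one residue class modulo $\fw$. The class is arbitrary unless the summand determines it.

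Fix a smooth real function $\chi$ supported in $[-1,1]$ with $\chi(0)\geq1/2$ and $\int_0^1\chi'^2=1$. With $R=X^{1/4t}$ and $\kappa=\varrho_K\varphi(\fw)/N\fw$, define
\[
\nu_0(x)=\kappa\log R\,\bigg(\sum_{\substack{\fd\mid x\\(\fd,\fw)=1}}\mu(\fd)\chi\Big(\frac{\log N\fd}{\log R}\Big)\bigg)^2,\qquad
\nu=\frac{1+\nu_0}{2}\cdot\one .
\]
Let $\Lambda(x)=\log N(x)$ if $x$ is prime and $\Lambda(x)=0$ otherwise. For large $B$ we have
\begin{equation}\label{2.3}
\kappa\Lambda\one\leq A\nu\quad\text{and}\quad \one\leq2\nu,\qquad\text{where } A=40t .
\end{equation}
For $a\neq0$ put $\fs(a)=\prod_{\fp\mid a,\ \fp\nmid\fw}(1+C/N\fp)$. The next lemma is the usual Goldston--Y\i ld\i r\i m computation, in the form of \cite{GT10,TZ08}. We include it because the constants must not depend on $K$.

\begin{lem}\label{lem2.2}
Let $1\leq s\leq t$, let $\nu_1,\ldots,\nu_s\in\{\nu,\one\}$, and let $a_i\in\OO$ with $\|a_i\|\ll Be^{-I}$. Then $\EE_x\prod_i\nu_i(x+a_i)\ll L^{O_k(1)}$. If the $a_i$ are distinct, then
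\[
\EE_x\prod_{i=1}^s\nu_i(x+a_i)=1+O_k\Big(\eta+\sum_{i<i'}\big(\fs(a_i-a_{i'})-1\big)\Big)+o(1).
\]
\end{lem}

\begin{proof}
The cutoffs restrict $x$ to a convex set of volume $(1+O(e^{-I}))\vol(B\Omega)$. By multilinearity it suffices to average $\prod_{i\leq s}\nu_0(x+a_i)$ over such a set. Expand the squares. Each resulting system of congruences confines $x$ to at most one class modulo an ideal of norm $O(X^{1/2})$. Such a class has the expected number of points in our set, with relative error $O(B^{-1/2})$.

Write $\chi(y)=\int\phi(\xi)e^{-(1+i\xi)y}d\xi$ with $\phi$ a Schwartz function. Put $z_l=(1+i\xi_l)/\log R$ and $z_l'=(1+i\xi_l')/\log R$. Up to $o(1)$ the average equals
\[
(\kappa\log R)^s\int\prod_{\fp\nmid\fw}E_\fp\ \prod_{l=1}^s\phi(\xi_l)\phi(\xi_l')\,d\xi_l\,d\xi_l',
\]
where $E_\fp=1+O_k(N\fp^{-1-1/\log R})$ for all $\fp$. This proves the first assertion, and allows us to restrict to $|\xi_l|,|\xi_l'|\leq L^{1/2}$. If the $a_l$ are distinct modulo $\fp$, then
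\[
E_\fp=1-\sum_{l}\big(N\fp^{-1-z_l}+N\fp^{-1-z_l'}-N\fp^{-1-z_l-z_l'}\big).
\]
Let $\zeta_\fw$ be $\zeta_K$ without the Euler factors dividing $\fw$; its residue is $\kappa$. We compare $\prod E_\fp$ with
\[
\prod_l\frac{\zeta_\fw(1+z_l+z_l')}{\zeta_\fw(1+z_l)\zeta_\fw(1+z_l')}=\big(1+O(L^{-1/2})\big)\prod_l\frac{z_lz_l'}{\kappa(z_l+z_l')}.
\]
The ratio of the factors at $\fp$ is $1+O_k(N\fp^{-1})$, and it is $1+O_k(N\fp^{-2})$ if the $a_l$ are distinct modulo $\fp$. By \eqref{2.2}, $\sum_{\fp\nmid\fw}N\fp^{-2}\leq\eta$. As $C$ is large, the product of these ratios differs from $1$ by at most the $O_k$ term in the statement. It remains to note that
\[
\iint\frac{(1+i\xi)(1+i\xi')}{2+i\xi+i\xi'}\,\phi(\xi)\phi(\xi')\,d\xi\,d\xi'=\int_0^\infty\chi'(y)^2\,dy=1.\qedhere
\]
\end{proof}

\begin{defn}
Linear forms $a_i(\mathbf u)=\sum_lc_{il}u_l$, with coefficients in $\OO$ independent of $B$, are separated if for all $i\neq i'$ there is an $l$ with $c_{il}-c_{i'l}\in\cD$.
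\end{defn}

The variables $u_l$ will always be independent copies of $u$.

\begin{prop}\label{prop2.1}
If $1\leq s\leq t$, the forms $a_1,\ldots,a_s$ are separated, and $\nu_i\in\{\nu,\one\}$, then
\[
\EE_{\mathbf u}\,\EE_x\prod_{i=1}^s\nu_i(x+a_i(\mathbf u))=1+o_\eta(1).
\]
\end{prop}

\begin{proof}
By (U3), two of the forms coincide with probability $O(L^{-r})$. Since $r$ is large, this event contributes $o(1)$ by Lemma \ref{lem2.2}. Now fix $i\neq i'$. Choose $l$ as in the definition, and condition on everything except the exponent $j$ in $u_l$. Then $a_i-a_{i'}=c\theta^j+c'$, where every prime factor of $c$ divides $\fw$. An ideal $\fd$ coprime to $\fw$ divides this element with probability at most $1/\ord_\fd(\theta)+1/I$. Expand $\fs$ as a sum over $\fd$. Only divisors of the product of the non-zero values $c\theta^j+c'$ occur, so \eqref{2.2} and \eqref{2.1} give
\[
\EE_j\,1_{a_i\neq a_{i'}}\big(\fs(a_i-a_{i'})-1\big)\leq\eta+O\big((\log L)^C/I\big).
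\]
The proposition follows from Lemma \ref{lem2.2}.
\end{proof}

\section{PET induction over an arbitrary set of differences.}

\begin{prop}\label{prop3.1}
Let $m\leq2k$, let $a_0,\ldots,a_m$ be separated, and let $F_1,\ldots,F_m$ be real functions with $|F_i|\leq\nu$. Then, uniformly in these functions,
\begin{equation}\label{3.1}
\EE_{\mathbf u}\,\EE_x\ (\nu-\one)(x+a_0(\mathbf u))\prod_{i=1}^mF_i(x+a_i(\mathbf u))=o_\eta(1).
\end{equation}
\end{prop}

\underline{Example}. Let $m=2$ and $F_0=\nu-\one$, and abbreviate the point $x+a_i(\mathbf u)+a_{i'}(\mathbf u')$ by the word $ii'$. Eliminating $F_2$ by the Cauchy--Schwarz inequality and translating $x$ leads to the average of
\[
\nu(22)\,F_1(12)\,F_1(21)\,F_0(02)\,F_0(20).
\]
After the substitution $x\to x-a_1(\mathbf u)$, the factor $F_1(12)$ is the only one that does not depend on $\mathbf u$, so it can be eliminated next. The resulting copies of $F_1(21)$ are then eliminated using $\mathbf u'$.

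\begin{proof}[Proof of Proposition \ref{prop3.1}]
Put $F_0=\nu-\one$. To a word $c=c_1\ldots c_p$ in the letters $0,\ldots,m$ attach the point $x+\sum_la_{c_l}(\mathbf u_l)$, where the $\mathbf u_l$ are independent copies of $\mathbf u$. Distinct words of the same length give separated forms. A \emph{system} is a set of distinct words of one length, each labelled by one of the symbols $F_0,\ldots,F_m,\nu$. Its \emph{value} is the average of the product of the labels, evaluated at the attached points. The left side of \eqref{3.1} is the value of a system of one-letter words.

Fix a position $l$ and a letter $q\geq1$. Suppose that some word has $c_l=q$, and that no such word is labelled $F_0$. Substitute $x\to x-a_q(\mathbf u_l)$. Since $u\in\Gamma$, the variable $x$ still runs over a fixed class modulo $\fw$. The factors with $c_l=q$ are now independent of $\mathbf u_l$. Bound each of them by $\nu$, and apply the Cauchy--Schwarz inequality with the product of these majorants as the weight, duplicating $\mathbf u_l$ into $\mathbf u_l,\mathbf u_l'$. The weight has average $\ls1$ by Proposition \ref{prop2.1}. Finally substitute $x\to x+a_q(\mathbf u_l)+a_q(\mathbf u_l')$.

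This shows that the square of the old value is $\ls$ the value of a new system, in which position $l$ is replaced by two positions according to the following rule.
\begin{itemize}
\item A word with $c_l=q$ gets the letters $qq$ there, and its label becomes $\nu$.
\item Any other word is replaced by two words, with the letters $c_lq$ and $qc_l$ there. Both keep the old label.
\end{itemize}
The new words are distinct, because the old word can be read off from each of them.

We perform this operation in rounds $q=m,m-1,\ldots,1$, maintaining the following property at the start of round $q$:
\begin{quote}
The labels are among $F_0,\ldots,F_q,\nu$. A word labelled $F_i$ has exactly one letter $i$, and its other letters exceed $q$. All letters of a word labelled $\nu$ exceed $q$.
\end{quote}
In round $q$ we treat, one after another, those positions present at the start of the round at which the letter $q$ occurs. At a position not yet treated, this letter occurs only in words labelled $F_q$, so the operation is allowed. Every word labelled $F_q$ has the letter $q$ at an untreated position, so no such label survives the round. All inserted letters equal $q$. Hence the property holds for $q-1$.

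There are fewer than $2^m$ operations, so there are never more than $t$ words. In the final system all labels are $\nu$ or $\nu-\one$, and the latter occurs. Expanding and using Proposition \ref{prop2.1}, the main terms cancel and the value is $o_\eta(1)$.
\end{proof}

For real functions supported in $B\Omega$ write
\[
\langle f,F\rangle=Y^{-1}\sum_{x\in\OO}f(x)F(x),\qquad\|f\|_2^2=\langle f,f\rangle,\qquad\|f\|_\nu^2=\langle\nu,f^2\rangle .
\]
If $f$ is supported on one class modulo $\fw$ and $|f|\leq A\nu$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{3.2}
|\langle f,F\rangle|\ls\|F\|_\nu .
\end{equation}
For $g\in\cD$ define $T_gf(x)=\EE_uf(x+gu)$ and $P_g=T_gT_{-g}$. With $\widehat f(\alpha)=\sum_xf(x)e(\alpha x)$ and $\Phi(\alpha)=\EE_u\,e(u\alpha)$, these operators have Fourier multipliers $\Phi(-g\alpha)$ and $|\Phi(g\alpha)|^2$. We apply them only boundedly many times, to functions supported at distance $\gg B$ from the complement of $B\Omega$. By (U1) the results are supported in such a region too. For such an $f$, on one class and with $|f|\leq A\nu$, Proposition \ref{prop3.1} gives
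\begin{equation}\label{3.3}
\|T_gf\|_\nu^2=\|T_gf\|_2^2+o_\eta(1),\qquad\|P_gf\|_\nu^2=\|P_gf\|_2^2+o_\eta(1).
\end{equation}
Here we used the forms $0,\,gu_1,\,gu_2$ and $0,\,g(u_1-u_2),\,g(u_3-u_4)$ respectively.

\section{Large values of exponential sums over units.}

We first choose a set $V_0\subseteq V$ of $p=(r+1)/\eps$ places such that
\begin{equation}\label{4.1}
\text{for each proper subfield $F$, two places outside $V_0$ lie over the same place of $F$.}
\end{equation}
Recall that $|V|\geq n/2$ and $n\geq9p$. If $[K:F]\geq3$, then $F$ has at most $n/3<|V|-p$ places, and any $V_0$ will do. If $[K:F]=2$, the places moved by the involution of $K/F$ fall into pairs lying over one place of $F$. There is at least one pair, since $K$ is not a CM field. If there are more than $p$ pairs, again any $V_0$ will do. A place is fixed by at most one involution and $|V|>4p$, so at most one involution has $p$ or fewer pairs. We let $V_0$ avoid one of its pairs.

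\begin{lem}\label{lem4.1}
There is a constant $C_1$ such that for every $C_2$ there is a random element $w\in\Gamma$, taking finitely many values, with
\[
|\EE_w\,e(\xi w)|\leq\eps^2/8\qquad\text{whenever } v\in V_0,\ \ \xi\in K_v,\ \ C_1\leq|\xi|\leq C_2 .
\]
\end{lem}

\begin{proof}
The closure of $\Gamma$ in $\prod_{v\in V_0}K_v^\times$ is a Lie group. Let $\mathfrak h\subseteq\prod_{v\in V_0}K_v$ be its Lie algebra. Suppose that the projection of $\mathfrak h$ to some $K_v$ is zero, or that $v$ is complex and the projection lies in $\R$. Then all elements of $\Gamma$ close enough to $1$ at the places of $V_0$ lie in a proper subfield $F$, namely $\Q$ or $\{x:x_v\in\R\}$.

Take $v',v''$ for this $F$ as in \eqref{4.1}. By the unit theorem there are $w_i\in\Gamma$ with $|(w_i)_v|\asymp1$ on $V_0$ and $|(w_i)_{v'}|/|(w_i)_{v''}|\to\infty$. By compactness, suitable quotients $w_i/w_{i'}$ are arbitrarily close to $1$ on $V_0$ and have different absolute values at $v'$ and $v''$. They are not in $F$, a contradiction.

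Hence some $\zeta\in\mathfrak h$ has all coordinates non-zero, and non-real at the complex places. Each curve $\exp(s\zeta_v)$, $0\leq s\leq1$, is an interval in $\R$ or an arc of non-vanishing curvature in $\mathbb C$. Therefore $\int_0^1e(\xi\exp(s\zeta_v))\,ds\to0$ as $\xi\to\infty$ in $K_v$. Choose $C_1$ so that these integrals have modulus at most $\eps^2/16$ for $|\xi|\geq C_1$. Now replace the integral by a Riemann sum, and the points $\exp(s\zeta)$ by nearby elements of $\Gamma$.
\end{proof}

We can now define $u$. Split $V_0$ into $1/\eps$ blocks of $r+1$ places. Let $\ell$ be a large constant, let $Z\to\infty$ through powers of two, and define $B_0$ by $B_0^n=e^{\ell rZ/2}$. The set
\[
\Delta=\big\{z\in\{0,\ldots,Z-1\}^r:\ z_0:=rZ/2-z_1-\cdots-z_r\geq0\big\}
\]
has at least $Z^r/2$ elements. For each block $\{v_0,\ldots,v_r\}$ and each $z\in\Delta$, the unit theorem provides $u_z\in\Gamma$ with
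\begin{equation}\label{4.2}
|(u_z)_{v_i}|\asymp B_0\,e^{-\ell z_i/d_{v_i}}\quad(0\leq i\leq r),\qquad|(u_z)_v|\asymp B_0\quad\text{for all other }v .
\end{equation}
These comparisons hold up to a factor $c_\Gamma^{1/2}$, where $c_\Gamma\geq1$ depends only on $\Gamma$. Take $w$ from Lemma \ref{lem4.1} with $C_2=2c_\Gamma e^\ell$, put $I=\lfloor Z^{1/4}\rfloor$, and let
\[
u=\theta^j\,w\,u_z .
\]
Here the block, the point $z\in\Delta$ and the exponent $j\in\{1,\ldots,I\}$ are uniform, and all choices are independent. Finally put $B=B_0e^{C_3I}$ with $C_3$ large. Then $L\asymp Z$, and (U1)--(U3) hold.

Let $\cS=\{\alpha\in\TT:|\EE_we(w\alpha)|\geq\eps\}$. Choose $0<\tau<1$ so that $|\EE_we(w\alpha)|\geq\eps/2$ within distance $c_\Gamma\tau$ of $\cS$. For any $\alpha\in\TT$ and $v\in V_0$, the set
\begin{equation}\label{4.3}
\{\xi\in K_v:\ |\xi|\leq c_\Gamma e^\ell,\ \ \operatorname{dist}(\alpha+\xi,\cS)\leq c_\Gamma\tau\}
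\end{equation}
is covered by $8\eps^{-2}$ balls of radius $C_1$. Indeed, if it contains $m$ points at mutual distance at least $C_1$, the Cauchy--Schwarz inequality gives $m^2\eps^2/4\leq m+m^2\eps^2/8$.

For the rest of this section fix $g\in\cD$, and put
\[
\cE=\{\alpha\in\TT:\ |\Phi(g\alpha)|\geq2\eps\}.
\]
A \emph{box} is a set $\cB=\{y\in K_\infty:|y_v|\leq\rho_v\text{ for all }v\}$, and its \emph{size} is $\prod_v\rho_v^{d_v}$. A \emph{cell} of that size is a set $\{\alpha\in\TT:gu'\alpha\in\xi+\cB\}$, with $u'$ a unit and $\xi\in\TT$.

\begin{lem}\label{lem4.2}
Let $\ell$ be sufficiently large and let $Z'\leq Z$ be a power of two. For every finite Borel measure $\sigma$ on $\TT$ there is a cell $\mathcal C$ of size $O(e^{-\ell rZ'/2})$ such that
\[
\sigma(\cE)\ll L^{r+1}e^{\ell rZ'/25}\,\sigma(\mathcal C).
\]
\end{lem}

\begin{proof}
Let $\alpha\in\cE$. For some block and some $j$, the set $U=\{z\in\Delta:g\theta^ju_z\alpha\in\cS\}$ has at least $\eps|\Delta|$ elements. So $U$ has density at least $\eps/2$ in some dyadic subcube of side $Z'$. Restrict to this subcube and shift coordinates so that it becomes $\{0,\ldots,Z'-1\}^r$. Remove from $U$ the points which violate
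\begin{equation}\label{4.4}
|z_1+\cdots+z_r-r(Z'-1)/2|\leq rZ'/100 .
\end{equation}
By Chebyshev's inequality, and since $r$ is large, the remaining density $\delta_r$ is at least $\eps/4$.

Choose $y_r,\ldots,y_1$ successively as follows. Given $y_{i+1},\ldots,y_r$, consider the fibres
\[
\mathcal F(i,a)=\{z:\ z_i=a,\ z_{i+1}=y_{i+1},\ldots,z_r=y_r\},\qquad 0\leq a<Z'.
\]
Let $y_i$ be a value of $a$ for which $U$ has the largest density in $\mathcal F(i,a)$, and call this density $\delta_{i-1}$. Then $\delta_r\leq\cdots\leq\delta_0=1$ and $y\in U$. Let $A_i$ be the set of $a$ for which the density is at least $\eps/800$. Since $\delta_i\leq\delta_{i-1}|A_i|/Z'+\eps/800$, we have
\begin{equation}\label{4.5}
\sum_{i=1}^r\Big(1-\frac{|A_i|}{Z'}\Big)\leq\sum_{i=1}^r\Big(1-\frac{\delta_i}{\delta_{i-1}}\Big)+\frac r{200}\leq\log\frac4\eps+\frac r{200}\leq\frac r{100}.
\end{equation}

There are $O(L^{r+1}2^{rZ'})$ possibilities for the block, $j$, the subcube, $y$ and the sets $A_i$. Keep only those $\alpha$ which give the possibility of largest $\sigma$-measure. For every $i$ and every $a\in A_i$ pick a point $z(i,a)\in\mathcal F(i,a)$, uniformly and independently. For each remaining $\alpha$, all these points lie in $U$ with probability at least $(\eps/800)^{rZ'}$. We can therefore fix the points so that this holds for all $\alpha$ in a set $\cE'$ with
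\begin{equation}\label{4.6}
\sigma(\cE)\ll L^{r+1}(1600/\eps)^{rZ'}\sigma(\cE').
\end{equation}

For $\alpha\in\cE'$ put $\xi=g\theta^ju_y\alpha$. For each chosen point $z$, the unit $\lambda_z=u_z/u_y$ satisfies $\lambda_z\xi\in\cS$. By \eqref{4.2} and \eqref{4.4}, up to a factor $c_\Gamma$ its absolute value is $e^{\ell(y_i-z_i)/d_{v_i}}$ at $v_i$ for $1\leq i\leq r$, is at most $e^{\ell rZ'/(50d_{v_0})}$ at $v_0$, and is $1$ elsewhere.

We locate $\xi$ by successive subdivision. First cover $\TT$ by $O(e^{\ell rZ'/50})$ translates of the box with radius $\tau e^{-\ell rZ'/(50d_{v_0})}$ at $v_0$ and radius $\tau$ at all other places. Then treat $v=v_1,\ldots,v_r$ in this order. At $v=v_i$ we make steps $s=1,\ldots,y_i$. Step $s$ reduces the radius at $v$ from at most $e^{-\ell(s-1)/d_v}$ to $e^{-\ell s/d_v}$. After these steps we reduce it to $\tau e^{-\ell y_i/d_v}$, which multiplies the number of boxes by $O(1)$.

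Trivially, a step multiplies the number of boxes by at most $9e^\ell$. Suppose however that $a=y_i-s\in A_i$, and let $z=z(i,a)$. If $\xi^0$ is the centre of the current box, all coordinates of $\lambda_z(\xi-\xi^0)$ other than the one at $v$ have modulus at most $c_\Gamma\tau$. At $v_0,\ldots,v_{i-1}$ this holds because those radii have already been reduced. At the remaining places it holds because $\lambda_z$ has absolute value at most $c_\Gamma$ there. So the coordinate at $v$ lies in the set \eqref{4.3}, with $\lambda_z\xi^0$ in place of $\alpha$. Such a step therefore multiplies the number of boxes by at most a constant $C_4\geq9$ which is \emph{independent of $\ell$}.

By \eqref{4.5}, at most $rZ'/100$ steps are not of this kind. Hence $\cE'$ is covered by $O(C_4^{rZ'}e^{3\ell rZ'/100})$ cells. By \eqref{4.4} their size is at most
\[
\exp\big(-\ell(y_1+\cdots+y_r)-\ell rZ'/50\big)\ll e^{-\ell rZ'/2}.
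\]
The lemma follows from \eqref{4.6} once $e^{\ell/100}\geq1600\,C_4/\eps$.
\end{proof}

For $\gamma\in K$ let $\fq(\gamma)=\{x\in\OO:x\gamma\in\OO^\vee\}$ be its denominator, and let $q(\gamma)=N\fq(\gamma)$. Define
\[
H(\beta)=\prod_v(1+B|\beta_v|)^{d_v},\qquad\hgt(\alpha)=\min_{\alpha=\gamma+\beta}q(\gamma)H(\beta).
\]
For a constant $D$, let $\fM\subseteq\TT$ be the set of points $\gamma+\beta$ with $q(\gamma)\leq L^D$ and $H(\beta)\leq\exp(L^{1/3})$.

\begin{prop}\label{prop4.1}
For every $E>0$, if $D$ is large enough then
\[
\int_{\cE\setminus\fM}\big(\hgt(\alpha)^{-1}+X^{-1/3}\big)\,d\alpha\ll X^{-1}L^{-E}.
\]
\end{prop}

\begin{proof}
Lemma \ref{lem4.2}, with $Z'=Z$ and Haar measure, shows that $\cE$ has measure at most $X^{-23/25+o(1)}\ll X^{-9/10}$. This disposes of the term $X^{-1/3}$, and of all $\alpha$ with $\hgt(\alpha)>X^{1/5}$. It remains to bound
\begin{equation}\label{4.7}
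\sum_{\gamma\in K/\OO^\vee}\frac1{q(\gamma)}\int1_\cE(\gamma+\beta)\,\frac{d\beta}{H(\beta)},
\end{equation}
restricted to $q(\gamma)H(\beta)\leq X^{1/5}$ and to pairs with $q(\gamma)>L^D$ or $H(\beta)>\exp(L^{1/3})$.

Fix $\beta$ and $1\leq Q\ll X^{1/5}$. Let $Z'$ be the least power of two with $e^{\ell rZ'/2}\geq C_5Q^2$, where $C_5$ is large; then $Z'\leq Z$ and $e^{\ell rZ'}\ll Q^8$. Suppose that $\gamma+\beta$ and $\gamma'+\beta$ lie in one cell of size $O(e^{-\ell rZ'/2})$, with $q(\gamma),q(\gamma')\leq Q$. Then $gu'(\gamma-\gamma')$ has a representative in $2\cB$. This representative belongs to the fractional ideal $(\fq(\gamma)\fq(\gamma'))^{-1}\OO^\vee$, whose non-zero elements have norm $\gg Q^{-2}$. So it is zero, and the cell contains $O(1)$ such points. Applying Lemma \ref{lem4.2} to counting measure, we obtain
\[
\#\{\gamma:\ q(\gamma)\leq Q,\ \gamma+\beta\in\cE\}\ll L^{r+1}Q^{1/2}.
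\]
Since $\int_{H(\beta)\leq X}d\beta/H(\beta)\ll L^n/X$, the terms of \eqref{4.7} with $q(\gamma)>L^D$ contribute $O(X^{-1}L^{n+r+1-D/2})$.

There remain $O(L^{2D})$ values of $\gamma$. Split the range $\exp(L^{1/3})<H(\beta)\leq X$ into $O(L^n)$ dyadic pieces. Each lies in a box $|\beta_v|\leq R_v/B$, with $H(\beta)\asymp\prod R_v^{d_v}$ on the piece and $R_v\geq\exp(L^{3/10})$ for some $v$. It suffices to show that $\gamma+\beta\in\cE$ for a proportion $O(L^re^{-\eps^2I/16})$ of this box.

At most one block contains $v$, and it has probability $\eps$. So if $\alpha=\gamma+\beta\in\cE$, one of the $O(L^r)$ units $u'=wu_z$ from the other blocks satisfies $|\EE_je(g\theta^ju'\alpha)|\geq\eps$. For some fourth root of unity $\omega$, the numbers $s_j=\operatorname{Re}(\omega\,e(g\theta^ju'\alpha))$ then have sum at least $\eps I/2$, and consequently
\[
\prod_{j=1}^I(1+\eps s_j/4)\geq e^{\eps^2I/16}.
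\]
Fix $u'$, $\omega$ and all coordinates of $\beta$ except $\beta_v$. By \eqref{4.2} the frequencies $(g\theta^ju')_v$ have modulus at least $Be^{-O(I)}$. Consecutive moduli differ by a fixed factor of at least $3$, so the same bound holds for all their non-trivial combinations with coefficients $0,\pm1$. The mean of the above Riesz product over $|\beta_v|\leq R_v/B$ is therefore $1+O(e^{O(I)}/R_v)\leq2$. Markov's inequality completes the proof.
\end{proof}

\section{Exponential sums over primes and the estimate for pairs.}

Fix a smooth function $0\leq\psi\leq1$, supported in the interior of $\Omega$, with $\int\psi^k\geq\frac34\vol\Omega$. Put $\psi_B(x)=\psi(x/B)$, and for $h\in\HH$ define
\[
\Lambda_h=\kappa\Lambda\psi_B\,1_{b+h+\fw},\qquad f_h=(\kappa\Lambda-1)\psi_B\,1_{b+h+\fw}.
\]
By \eqref{2.3} both functions are bounded in modulus by $A\nu$. We use Mitsui's prime number theorem \cite{Mit56}, in the form stated in \cite[\S1.2]{Kai22}.

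\begin{thmC}
Let $D'>0$, let $\mathcal C\subseteq\{\|y\|<4B\}$ be open and convex, let $N\fq\leq L^{D'}$, and let $a$ be coprime to $\fq$. Then, for some $c=c(K,D')>0$,
\[
\sum_{x\in\mathcal C,\ x\equiv a\ (\fq)}\Lambda(x)=\frac{\vol\mathcal C}{\varrho_K\,\varphi(\fq)}+O\big(Xe^{-c\sqrt L}\big).
\]
\end{thmC}

We also need Vinogradov's estimate (cf.\ \cite{Mit60}), with exponents that do not depend on the degree.

\begin{lem}\label{lem5.1}
One has $\widehat{f_h}(\alpha)\ll XL^{O(1)}\big(\hgt(\alpha)^{-1/2}+X^{-1/6}\big)$.
\end{lem}

\begin{proof}
We start with a counting estimate. Fix a fractional ideal $\fc$, let $\|\cdot\|_\fc$ be the distance to the lattice $\fc\OO^\vee$, and put
\[
\cN(M)=\#\{m\in\fc:\ \|m\|\leq M,\ \|m\alpha\|_\fc\leq M/B\}.
\]
Cutting the two ranges into smaller pieces and taking differences gives $\cN(\lambda M)\ll\lambda^{2n}\cN(M)$ for $\lambda\geq1$. We claim that, for a small constant $c>0$,
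\begin{equation}\label{5.1}
\cN(M)-1\ll M^n/\hgt(\alpha)\qquad\text{if }M\leq cB^{1/2}.
\end{equation}
Lift $\alpha$ to $K_\infty$. Let $m,m'\neq0$ be counted, and let $a,a'\in\fc\OO^\vee$ be nearest to $m\alpha,m'\alpha$. Then $m'a-ma'\in\fc^2\OO^\vee$ has $\|m'a-ma'\|\leq2c^2$, so it vanishes. Thus $\gamma=a/m$ does not depend on $m$. With $\beta=\alpha-\gamma$, every such $m$ lies in $\fc\,\fq(\gamma)$ and satisfies $|m_v|\leq2M/(1+B|\beta_v|)$. A box of size $S$ contains $O(S/N\fa)$ non-zero elements of a fractional ideal $\fa$, as one sees after making its radii comparable by means of a unit. This proves \eqref{5.1}.

Detect the congruence modulo $\fw$ by additive characters, which changes $\hgt(\alpha)$ by a bounded factor. Higher prime powers contribute $O(X^{1/2}L)$. Apply Vaughan's identity for ideals, with both parameters equal to $X^{1/3}$, and split into ideal classes and dyadic ranges. In a factorization $(x)=\fm\fn$ write $\fm=m\fc^{-1}$, with $\fc$ from a fixed finite set and with one fixed $m\in\fc$ for each $\fm$, chosen so that $|m_v|\asymp M$ for all $v$. Then $x=my$ with $y\in\fc^{-1}$. We obtain $O(L)$ sums
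\[
\Sigma=\sum_m\sum_{y\in\fc^{-1}}a_mb_y\,\psi_B(my)\,e(\alpha my),
\]
whose coefficients are bounded by $L^{O(1)}$ times the divisor function. In the sums of Type I, $M\ll B^{1/3}$ and $b_y$ is $1$ or $\log N(y\fc)$; these include the contribution of the term $-1$ in $f_h$. In the sums of Type II we may assume by symmetry that $B^{1/3}\ll M\ll B^{1/2}$.

In the first case, Poisson summation bounds the sum over $y$ by $O(L(B/M)^n(1+B\|m\alpha\|_\fc/M)^{-E})$ for any $E$. Summing over dyadic $\lambda\geq1$ and using \eqref{5.1},
\[
\Sigma\ll L^{O(1)}(B/M)^n\sum_\lambda\lambda^{-E}\big(\cN(\lambda M)-1\big)\ll L^{O(1)}\big(X/\hgt(\alpha)+1\big).
\]
Here we used that the Type I coefficients $a_m$ are $O(L)$. The terms not covered by \eqref{5.1} have $\lambda\gg B^{1/6}$ and are negligible.

In the second case apply the Cauchy--Schwarz inequality in $y$, and then Poisson summation to $\sum_y\psi_B(my)\psi_B(m'y)e(\alpha(m-m')y)$. This gives
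\[
|\Sigma|^2\ll L^{O(1)}(B/M)^{2n}M^n\sum_\lambda\lambda^{-E}\cN(\lambda M)\ll L^{O(1)}X^2\big(M^{-n}+\hgt(\alpha)^{-1}\big).\qedhere
\]
\end{proof}

\begin{prop}\label{prop5.1}
For all $g\in\cD$ and $h\in\HH$ one has $\|T_gf_h\|_2\ls\eps+o_\eta(1)$.
\end{prop}

\begin{proof}
Write $f=f_h$. By Lemma \ref{lem5.1} and Proposition \ref{prop4.1} we can fix $D$ so that
\begin{equation}\label{5.2}
Y^{-1}\int_{\cE\setminus\fM}|\widehat f|^2=o(1).
\end{equation}
On $\fM$ we apply Theorem C in cubes of side $B\exp(-L^{2/5})$, and get
\[
\widehat f(\gamma+\beta)=c(\gamma)\int\psi_B(y)e(\beta y)\,dy+O\big(X\exp(-\tfrac12L^{2/5})\big).
\]
Here $c(\gamma)$ is the mean value on $\OO$ of the periodic function
\[
1_{b+h+\fw}(x)\,\bigg(\prod_{\fp\mid\fq(\gamma),\ \fp\nmid\fw}\frac{1_{\fp\nmid x}}{1-1/N\fp}-1\bigg)\,e(\gamma x).
\]
By the Chinese remainder theorem, $c(\gamma)$ vanishes unless $\fq(\gamma)=\fq_0\fd$ with $\fq_0\mid\fw$ and with $\fd\neq\OO$ squarefree and coprime to $\fw$. In that case $|c(\gamma)|=1/(N\fw\,\varphi(\fd))$. By orthogonality and (U2), for every $\beta$,
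\[
\sum_{\fq(\gamma)\mid\fw\fd}|\Phi(g\gamma+g\beta)|^2\leq N(\fw\fd)\,\mathbb P(u_1\equiv u_2\bmod\fd)\leq N(\fw\fd)\Big(\frac1{\ord_\fd(\theta)}+\frac1I\Big).
\]
The set $\fM$ has measure $O(X^{-1}\exp(2L^{1/3}))$. So Plancherel's theorem in $\beta$ and \eqref{2.2} yield
\begin{equation}\label{5.3}
Y^{-1}\int_\fM|\widehat f(\alpha)\Phi(g\alpha)|^2d\alpha\leq2\sum_{N\fd\leq L^D}\frac{N\fd}{\varphi(\fd)^2}\Big(\frac1{\ord_\fd(\theta)}+\frac1I\Big)+o(1)\leq2\eta+o(1),
\end{equation}
where $\fd$ is restricted as above.

Outside $\cE$ we have $|\Phi(g\alpha)|^4\leq4\eps^2|\Phi(g\alpha)|^2$. Together with \eqref{5.2} and \eqref{5.3} this gives
\[
\|P_gf\|_2^2\leq4\eps^2\|T_gf\|_2^2+o_\eta(1).
\]
On the other hand, by \eqref{3.2} and \eqref{3.3},
\[
\|T_gf\|_2^2=\langle f,P_gf\rangle\ls\|P_gf\|_\nu\leq\|P_gf\|_2+o_\eta(1).
\]
Hence $\|T_gf\|_2^2\ls\eps\|T_gf\|_2+o_\eta(1)$, and the proposition follows.
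\end{proof}

\section{Dual functions and a Bessel-type inequality.}

Let $\cT\subseteq\HH$ with $1\leq|\cT|<k$, fix $h_*\in\cT$, and put
\[
W(x,u)=\psi_B(x+h_*u)^{k-1-|\cT|}\prod_{h'\in\cT}\Lambda_{h'}(x+h'u).
\]

\begin{defn}
For $h\in\HH\setminus\cT$, the dual function of $\cT$ at $h$ is $F_h(y)=\EE_uW(y-hu,u)$.
\end{defn}

It is supported on the class $b+h$ modulo $\fw$, and for any $G$ it satisfies
\begin{equation}\label{6.1}
\langle G,F_h\rangle=\EE_u\,\EE_x\,W(x,u)\,G(x+hu).
\end{equation}

\begin{prop}\label{prop6.1}
For any distinct $h_1,\ldots,h_J\in\HH\setminus\cT$,
\[
\min_{1\leq j\leq J}|\langle f_{h_j},F_{h_j}\rangle|\ls J^{-1/4}+o_\eta(1).
\]
\end{prop}

\begin{proof}
Abbreviate $f_j=f_{h_j}$ and $F_j=F_{h_j}$. We first check that $F_j$ is essentially bounded. We have $0\leq F_j\leq A^kN_j$, where
\[
N_j(y)=\EE_u\prod_{h\in\cT}\nu(y+(h-h_j)u).
\]
Expanding the square and using Proposition \ref{prop2.1} gives $\EE_y\,\nu(y)(N_j(y)-1)^2=o_\eta(1)$. So $\widetilde F_j=\min(F_j,A^k)$ satisfies
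\begin{equation}\label{6.2}
\|F_j-\widetilde F_j\|_2=o_\eta(1),\qquad\|\widetilde F_j\|_2\ls1 .
\end{equation}

Next we suppress the frequencies at which two of the shifts can interact. Let
\[
\Pi=\prod_{i<j}(1-P_{h_i-h_j})^{J^2},\qquad G_j=\Pi\widetilde F_j .
\]
The operator $\Pi$ preserves residue classes modulo $\fw$, its multiplier takes values in $[0,1]$, and $|G_j|\leq2^{J^4}A^k$. The multiplier of $1-\Pi$ is at most $J^2\sum_{i<j}|\Phi((h_i-h_j)\alpha)|$. Hence Proposition \ref{prop5.1} gives
\[
\|f_j-\Pi f_j\|_2\ls J^4\eps+o_\eta(1)=J^{-1}+o_\eta(1).
\]
Since $\Pi$ is self-adjoint, \eqref{3.2} and \eqref{6.2} now imply
\[
|\langle f_j,F_j\rangle|\ls\|\Pi F_j\|_\nu+J^{-1}+o_\eta(1).
\]

To remove the weight, expand $\Pi$ in $\langle\nu-\one,(\Pi F_j)^2\rangle$. The result is a linear combination of averages as in \eqref{3.1}, with total coefficient mass bounded in terms of $k$ and $J$. The forms that occur are
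\[
0,\qquad a(\mathbf u)+(h-h_j)u_1,\qquad a'(\mathbf u')+(h-h_j)u_2\qquad(h\in\cT),
\]
where $a,a'$ do not involve $u_1,u_2$. They are separated, so Proposition \ref{prop3.1} shows that $\|\Pi F_j\|_\nu^2=\|\Pi F_j\|_2^2+o_\eta(1)$. Using \eqref{6.2} again,
\begin{equation}\label{6.3}
|\langle f_j,F_j\rangle|\ls\|G_j\|_2+J^{-1}+o_\eta(1).
\end{equation}

It remains to show that the $G_j$ cannot all be large. From $\Pi^2\leq\Pi$, \eqref{6.2} and \eqref{6.1} we get
\[
\sum_j\|G_j\|_2^2\leq\sum_j\langle G_j,\widetilde F_j\rangle=\EE_u\,\EE_x\,W(x,u)\sum_jG_j(x+h_ju)+o_\eta(1).
\]
By the Cauchy--Schwarz inequality and Proposition \ref{prop2.1}, the square of the last average is
\[
\ls\EE_u\,\EE_x\prod_{h\in\cT}\nu(x+hu)\,\Big(\sum_jG_j(x+h_ju)\Big)^2 .
\]
Expand the square. The functions $G_j$ and $G_j^2$ are bounded by a multiple of $\nu$ depending only on $k$ and $J$. Thus Proposition \ref{prop3.1} allows us to replace the factors $\nu$ by $\one$, one at a time, and these cutoffs equal $1$ on the support of the other factors. The expression becomes
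\[
\sum_j\|G_j\|_2^2+\sum_{i\neq j}\langle G_i,T_{h_j-h_i}\Pi\widetilde F_j\rangle+o_\eta(1).
\]
The multiplier of $T_{h_j-h_i}\Pi$ has modulus at most $\max_{0\leq s\leq1}s(1-s^2)^{J^2}\leq1/J$, so both sums are $O_k(J)$. We conclude that
\[
\sum_j\|G_j\|_2^2\ls J^{1/2}+o_\eta(1),
\]
and the proposition follows from \eqref{6.3}.
\end{proof}

\section{Proof of Theorems 1 and 2.}

\begin{proof}[Proof of Theorem 2]
For $\cT\subseteq\HH$ with $1\leq|\cT|\leq k$ put
\[
\rho(\cT)=\EE_u\,\EE_x\ \psi_B(x)^{k-|\cT|}\prod_{h\in\cT}\Lambda_h(x+hu).
\]
By (U1) we have $\psi_B(x+hu)=\psi_B(x)+O(e^{-I})$. Hence Theorem C gives $\rho(\{h\})\geq1/2$ for large $B$. For the same reason, in the notation of Section 6,
\[
\rho(\cT\cup\{h\})-\rho(\cT)=\langle f_h,F_h\rangle+o(1).
\]
If $\cT=\{h_*\}$, then \eqref{3.2}, \eqref{3.3} and Proposition \ref{prop5.1} give, for every $h\neq h_*$,
\[
|\langle f_h,F_h\rangle|=|\langle\psi_B^{k-2}\Lambda_{h_*},T_{h-h_*}f_h\rangle|\ls\eps+o_\eta(1).
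\]
For larger $\cT$ we use Proposition \ref{prop6.1}. Take $J$ large in terms of $k$, then $\eta$ small, and then $B$ large. The inequality
\[
|\rho(\cT\cup\{h\})-\rho(\cT)|\leq\frac1{4k}
\]
now holds for all $h\in\HH\setminus\cT$ if $|\cT|=1$, and with fewer than $J$ exceptions if $2\leq|\cT|<k$. So the family
\[
\cG_B=\Big\{\cT\subseteq\HH:\ 2\leq|\cT|\leq k,\ \ \rho(\cT)\geq\frac12-\frac{|\cT|}{4k}\Big\}
\]
contains all pairs and has the required extension property.

As $\HH$ is finite, one family $\cG(\HH)$ equals $\cG_B$ for arbitrarily large $B$. Let $\cT\in\cG(\HH)$. For each of these $B$ we have $\rho(\cT)\geq1/4$, so there are a unit $u$ and an $x$ of norm $\asymp X$ such that $x+hu$ is prime for all $h\in\cT$. Then all the elements $xu^{-1}+h$ are prime, and $\cT$ is prime-producing.
\end{proof}

\begin{proof}[Proof of Theorem 1]
Let $m_0=2J^k$, and let $\fm$ be the product of the prime ideals of norm at most $m_0$, so that $N\fm\leq(m_0!)^n$. Call an admissible set with $k$ elements \emph{bad} if it is not prime-producing. By downward induction, call an admissible set $\cT$ with $2\leq|\cT|<k$ bad if at least $JN\fm$ of its admissible one-element extensions are bad.

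We claim that every bad set is the root of a tree of bad sets with the following two properties. Each vertex with fewer than $k$ elements has $J$ of its one-element extensions as children. Moreover, there is a class $b$ modulo $\fm$ such that $b+h$ is coprime to $\fm$ for every $h$ occurring in the tree. For sets with $k$ elements this follows from admissibility. For a smaller bad set, apply the claim to $JN\fm$ bad extensions, and keep $J$ of them which share the same class $b$.

Suppose that some pair is bad, and let $\HH$ be the union of the vertices of its tree. Then $|\HH|\leq m_0$, so $\HH$ misses a class modulo each prime ideal of norm greater than $m_0$. It misses $-b$ modulo each of the others. Thus $\HH$ is admissible. By Theorem 2 we can pass from the root to a leaf through members of $\cG(\HH)$. That leaf is both prime-producing and bad, a contradiction.

Let $\cG$ consist of the admissible sets with between $2$ and $k$ elements which are not bad. Then (i) and (ii) hold with $C_0=J\cdot m_0!$. An admissible set with fewer than $k$ elements has infinitely many admissible extensions, since one may add any element congruent modulo $k!$ to one already present. So each member of $\cG$ lies in a member with $k$ elements, and is therefore prime-producing.

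Finally, order an admissible $k$-element set which is not prime-producing, and consider its shortest initial segment of length at least two that is outside $\cG$. By (i) this segment has length at least three. By (ii) its last entry has at most $C_0^n$ possible values once the earlier entries are given. This proves the last assertion of the theorem.
\end{proof}

\begin{thebibliography}{CHLPT15}
\small

\bibitem[Ber87]{Ber87} V. Bergelson, \emph{Weakly mixing PET}, Ergodic Theory Dynam. Systems 7 (1987).

\bibitem[BLMV09]{BLMV09} J. Bourgain, E. Lindenstrauss, P. Michel and A. Venkatesh, \emph{Some effective results for $\times a\times b$}, Ergodic Theory Dynam. Systems 29 (2009).

\bibitem[CHLPT15]{CHLPT15} A. Castillo, C. Hall, R. J. Lemke Oliver, P. Pollack and L. Thompson, \emph{Bounded gaps between primes in number fields and function fields}, Proc. Amer. Math. Soc. 143 (2015).

\bibitem[CFZ15]{CFZ15} D. Conlon, J. Fox and Y. Zhao, \emph{A relative Szemer\'edi theorem}, Geom. Funct. Anal. 25 (2015).

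\bibitem[Dic04]{Dic04} L. E. Dickson, \emph{A new extension of Dirichlet's theorem on prime numbers}, Messenger of Math. 33 (1904).

\bibitem[EL03]{EL03} M. Einsiedler and E. Lindenstrauss, \emph{Rigidity properties of $\mathbb Z^d$-actions on tori and solenoids}, Electron. Res. Announc. Amer. Math. Soc. 9 (2003).

\bibitem[Gal75]{Gal75} P. X. Gallagher, \emph{Primes and powers of 2}, Invent. Math. 29 (1975).

\bibitem[GT08]{GT08} B. Green and T. Tao, \emph{The primes contain arbitrarily long arithmetic progressions}, Ann. of Math. 167 (2008).

\bibitem[GT10]{GT10} B. Green and T. Tao, \emph{Linear equations in primes}, Ann. of Math. 171 (2010).

\bibitem[GS00]{GS00} R. Gross and J. H. Smith, \emph{A generalization of a conjecture of Hardy and Littlewood to algebraic number fields}, Rocky Mountain J. Math. 30 (2000).

\bibitem[HL23]{HL23} G. H. Hardy and J. E. Littlewood, \emph{Some problems of `Partitio numerorum' III}, Acta Math. 44 (1923).

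\bibitem[Hos95]{Hos95} B. Host, \emph{Nombres normaux, entropie, translations}, Israel J. Math. 91 (1995).

\bibitem[Kai22]{Kai22} W. Kai, \emph{Notes on Mitsui's Prime Number Theorem with Siegel zeros}, arXiv:2209.11816.

\bibitem[Kai23]{Kai23} W. Kai, \emph{Linear patterns of prime elements in number fields}, preprint (2023).

\bibitem[Lin53]{Lin53} Yu. V. Linnik, \emph{Addition of prime numbers with powers of one and the same number}, Mat. Sbornik 32 (1953).

\bibitem[MRT15]{MRT15} K. Matom\"aki, M. Radziwi\l\l{} and T. Tao, \emph{An averaged form of Chowla's conjecture}, Algebra Number Theory 9 (2015).

\bibitem[May15]{May15} J. Maynard, \emph{Small gaps between primes}, Ann. of Math. 181 (2015).

\bibitem[Mit56]{Mit56} T. Mitsui, \emph{Generalized prime number theorem}, Jap. J. Math. 26 (1956).

\bibitem[Mit60]{Mit60} T. Mitsui, \emph{On the Goldbach problem in an algebraic number field I, II}, J. Math. Soc. Japan 12 (1960).

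\bibitem[PR03]{PR03} J. Pintz and I. Z. Ruzsa, \emph{On Linnik's approximation to Goldbach's problem, I}, Acta Arith. 109 (2003).

\bibitem[Rah24]{Rah24} H. Rahaman, \emph{Primes in tuples of linear forms in number fields and function fields}, arXiv:2409.04705.

\bibitem[Rom34]{Rom34} N. P. Romanoff, \emph{\"Uber einige S\"atze der additiven Zahlentheorie}, Math. Ann. 109 (1934).

\bibitem[Rud90]{Rud90} D. J. Rudolph, \emph{$\times2$ and $\times3$ invariant measures and entropy}, Ergodic Theory Dynam. Systems 10 (1990).

\bibitem[SS22]{SS22} W. Sawin and M. Shusterman, \emph{On the Chowla and twin primes conjectures over $\mathbb F_q[T]$}, Ann. of Math. 196 (2022).

\bibitem[TZ08]{TZ08} T. Tao and T. Ziegler, \emph{The primes contain arbitrarily long polynomial progressions}, Acta Math. 201 (2008).

\bibitem[TZ15]{TZ15} T. Tao and T. Ziegler, \emph{Narrow progressions in the primes}, in Analytic Number Theory, Springer, 2015.

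\bibitem[Zha14]{Zha14} Y. Zhang, \emph{Bounded gaps between primes}, Ann. of Math. 179 (2014).

\end{thebibliography}

\end{document}
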